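# Optimal Online Portfolio Selection in Nearly Linear Time via Gaussian Dikin Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cover's universal portfolio has regret $O(d\log T)$ on $d+1$ assets over $T$ rounds, which is optimal. The algorithms known to attain this bound spend time polynomial in $T$ on each round. Faster algorithms have regret bounds that are quadratic in $d$, polynomial in $T$, or dependent on the size of the gradients.

We show that this trade-off is unnecessary. A deterministic algorithm attains the optimal regret in $\widetilde O(d^2)$ amortized time per round. A randomized variant attains it in expectation, on every fixed sequence, in **total** time $\widetilde O(dT+d^3)$. For $T\ge d^2$, this is the time needed to read the input, up to logarithmic factors.

Both algorithms are interior-point methods that take only $\widetilde O(d)$ Newton steps over the whole horizon. Between Newton steps, the randomized one moves along a single Gaussian direction drawn from the Dikin metric. The method extends to convex bodies with self-concordant barriers, including the set of quantum states.

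## 1 Introduction

An investor divides her wealth among $d+1$ assets. Before each of $T$ rounds she chooses proportions $x_t$ in the simplex. Her wealth is then multiplied by $\langle p_t,x_t\rangle$, where $p_t\ge0$ is an arbitrary vector of price ratios. Cover (1991) showed that she can finish within a factor $T^{O(d)}$ of the best fixed proportions in hindsight. His strategy integrates over the simplex in every round. How much computation does the guarantee really require?

This question was highlighted by van Erven et al. (2020). We study it in the following form.

**Problem.** Let $K\subset\mathbb R^d$ be a convex body. In round $t\le T$, the learner chooses $x_t\in K$ and then sees an affine function $a_t\not\equiv0$ that is nonnegative on $K$. Using as little computation as possible, minimize
$$\mathrm{Reg}_T=\max_{u\in K}\sum_{t=1}^T\log a_t(u)-\sum_{t=1}^T\log a_t(x_t).$$

Portfolio selection is the case where $K$ is a simplex. No bound on the gradients of $\log a_t$ is assumed.

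Our randomized variant borrows an ingredient from the interior-point method (IPM) for sampling of Kook and Vempala (2024). They follow a barrier-regularized path, replace Newton steps by Gaussian steps in a local metric built as a sum of metrics, and control these steps on average rather than in the worst case. We use such Gaussian steps, also controlled on average, between Newton steps.

### 1.1 Warm-up: Dikin ellipsoids and Gaussian steps

Let $\phi$ be a $\nu$-self-concordant barrier for $K$. For $y\in\operatorname{int}K$, set
$$\|v\|_y^2=v^{\mathsf T}\nabla^2\phi(y)v,\qquad \|v\|_{y,\infty}=\inf\{s>0:\ y\pm v/s\in K\}.$$
The unit ball of the first norm, centered at $y$, is the *Dikin ellipsoid*. It lies in $K$, so $\|v\|_{y,\infty}\le\|v\|_y$.

Suppose that $H\succeq\nabla^2\phi(y)$ is fixed while a vector $g$ changes in every round. Updating the Newton direction $H^{-1}g$ costs $d^2$ operations. If we draw $\zeta\sim\mathcal N(0,H^{-1})$ once, then $\langle g,\zeta\rangle\zeta$ costs only $O(d)$ operations, and
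$$\mathbb E[\langle g,\zeta\rangle\zeta]=H^{-1}g.$$
This vector is about $\sqrt d$ times longer than $H^{-1}g$ in the $H$-norm. Feasibility, however, depends only on the second norm above.

**Definition 1.1.** The barrier has *average width* at most $\theta\ge1$ if $\mathbb E\|\zeta\|_{y,\infty}\le\theta$ for every $y\in\operatorname{int}K$ and $\zeta\sim\mathcal N(0,\nabla^2\phi(y)^{-1})$.

One can always take $\theta=\sqrt d$. For the simplex, $\theta=\sqrt{2\log(2d+2)}$ suffices.

### 1.2 Results

We count real arithmetic operations and draws of standard Gaussian or uniform variables. The horizon $T\ge2$ is known. The notation $\widetilde O$ hides polylogarithmic factors in $d,\nu,T$, and $\omega=2.38$ is an admissible exponent for matrix multiplication.

#### 1.2.1 Portfolio selection (§4.1)

**Theorem 1.2.** Let $K$ be the simplex of portfolios on $d+1$ assets.

1. A deterministic algorithm has $\mathrm{Reg}_T=O(d\log(dT))$ on every sequence, in total time $\widetilde O(d^2T)$.
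2. A randomized algorithm has $\mathbb E\,\mathrm{Reg}_T=O(d\log(dT))$ on every fixed sequence, in total time $\widetilde O(dT+d^2\min(d,T))$ and memory $\widetilde O(d^2)$.

For $T\ge d^2$, the minimax regret is $\Theta(d\log T)$ (Ordentlich and Cover, 1998). The lower bound also applies to randomized learners, since replacing $x_t$ by its mean cannot increase the expected loss. In this range, the second algorithm is therefore optimal in regret up to a constant and optimal in time up to logarithms.

#### 1.2.2 An online IPM for general bodies (§2 and §3)

**Theorem 1.3.** Let $\phi$ be a $\nu$-self-concordant barrier for $K$ with known minimizer and average width at most $\theta$. Put $D=d+\nu$. Let $\mathcal T$ bound the cost of evaluating $\nabla\phi$ and $\nabla^2\phi$ and of testing membership in $K$.

1. The deterministic variant of Algorithm 1 has $\mathrm{Reg}_T=O(D\log(\nu T))$. It takes $\widetilde O(D)$ Newton steps and total time
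$$\widetilde O\big(dDT+D(d^\omega+\mathcal T)\big).$$
2. The randomized variant has $\mathbb E\,\mathrm{Reg}_T=O(D\log(\nu T))$ on every fixed sequence. It takes $\widetilde O(D\theta^2)$ Newton steps and total time
$$\widetilde O\big(dT+D\theta^2(d^\omega+dD\theta^2+\mathcal T)\big).$$

#### 1.2.3 Further examples (§4.2 and §4.3)

**Corollary 1.4 (Quantum states).** Let $K$ be the set of $n\times n$ density matrices, and let $a_t(X)=\operatorname{Tr}(A_tX)$ with $0\ne A_t\succeq0$. Regret $O(n^2\log(nT))$ is attainable deterministically in time $\widetilde O(n^4T+n^{2\omega+2})$. On every fixed sequence, it is attainable in expectation in time $\widetilde O(n^2T+n^{2\omega+2})$.

**Corollary 1.5 (Exp-concave losses).** For $\alpha$-exp-concave losses that are finite on $\operatorname{int}K$, the deterministic variant has regret $O(\alpha^{-1}D\log(\nu T))$ using one subgradient per round. No Lipschitz assumption is needed.

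**Discussion.** The running times are amortized, and the constants are large and unoptimized. The nearly linear bound requires the sequence to be independent of the learner's random choices. We do not know whether a deterministic algorithm can match it.

### 1.3 Background and related work

**Portfolio selection.** The table lists the main bounds known to us; it does not cover preprints on this problem from 2026. We assume $T\ge d$, omit logarithms from running times, and write $G$ for a bound on the gradients.

| Algorithm | Regret | Time per round |
|---|---|---|
| Cover (1991); Kalai and Vempala (2002) | $d\log T$ | $\mathrm{poly}(d,T)$ |
| Online Newton step (Hazan et al., 2007) | $Gd\log T$ | $\mathrm{poly}(d)$ |
| Soft-Bayes (Orseau et al., 2017) | $\sqrt{dT\log d}$ | $d$ |
| Ada-BARRONS (Luo et al., 2018) | $d^2\log^4T$ | $d^{2.5}T$ |
| Mhammedi and Rakhlin (2022) | $d^2\log^5T$ | $d^3$ |
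| BISONS (Zimmert et al., 2022) | $d^2\log^2T$ | $\mathrm{poly}(d)$ |
| VB-FTRL (Jézéquel et al., 2022) | $d\log T$ | $d^2T$ |
| **This paper, deterministic** | $d\log T$ | $d^2$ |
| **This paper, randomized** | $d\log T$ | $d+d^3/T$ |

The candidate proposed by van Erven et al. (2020) was follow-the-regularized-leader with the logarithmic barrier. Zimmert et al. (2022) showed that its regret can be exponential in $d$.

**Quantum states and exp-concave losses.** For quantum states, Zimmert et al. (2022) obtain regret $O(n^3\log^2T)$. Tseng et al. (2023) obtain $O(n^2\log(n+T))$, with a cost per round that grows polynomially in $T$. For exp-concave losses with bounded gradients, Mhammedi and Gatmiry (2023) and Wang et al. (2025) reduce the cost of the online Newton step to about $d^2$ per round over long horizons.

**Techniques.** Several ingredients come from earlier work.

- The Dikin walk is due to Kannan and Narayanan (2012). Random points of Dikin ellipsoids were used in online learning by Abernethy et al. (2008) and Narayanan and Rakhlin (2010).
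- Quadratic surrogates come from Hazan et al. (2007), and tracking a minimizer by single Newton steps appears in Mhammedi and Rakhlin (2022).
- Restarting when the regret has become negative is an idea of Luo et al. (2018), also used in BISONS.
- Adding and deleting terms of a local metric recalls Vaidya (1996).
- Our sketching and sampling of terms follow Spielman and Srivastava (2011) and Cohen et al. (2016).

The new ingredients are the deletion rule and the block structure described in §2.1.

### 1.4 Preliminaries and notation

Write $\|v\|_A^2=v^{\mathsf T}Av$, and let $\|\cdot\|_y^*$ be dual to $\|\cdot\|_y$. For $r>-1$, put $\psi(r)=r-\log(1+r)\ge0$. Since $\sup_r(vr-\psi(r))=-v-\log(1-v)$,
$$vr-\tfrac45v^2\le\psi(r)\qquad\text{for }|v|\le\tfrac12,\ r>-1.\tag{1}$$

**Barriers.** Translate so that $\phi$ is minimized at $0$ and $\phi(0)=0$. The algorithm is affine invariant, so in the regret analysis we also assume $\nabla^2\phi(0)=I$. We use the following standard facts (Nesterov, 2018, §5.1 and §5.3). Here $y,u\in\operatorname{int}K$ and $\nu\ge1$.

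- **(F1)** The Dikin ellipsoid lies in $K$. Hence an affine function $a\ge0$ on $K$ satisfies $\|\nabla a\|_y^*\le a(y)$.
- **(F2)** If $\|h\|_y\le\delta<1$, then $(1-\delta)^2\nabla^2\phi(y)\preceq\nabla^2\phi(y+h)\preceq(1-\delta)^{-2}\nabla^2\phi(y)$.
- **(F3)** $\phi(u)\ge\phi(y)+\langle\nabla\phi(y),u-y\rangle+\psi(\|u-y\|_y)$.
- **(F4)** The function $e^{-\phi/\nu}$ is concave. Hence $\phi\le\nu\log T$ on $(1-1/T)K$.
- **(F5)** $K$ lies in the Euclidean ball of radius $3\nu$ about $0$. By (F1), it follows that $\nabla^2\phi(y)\succeq(3\nu)^{-2}I$.

**Shrinking.** The algorithm computes $z_t\in K$ and plays $x_t=(1-1/T)z_t$. Define $\ell_t(x)=a_t((1-1/T)x)$. By (F1) and (F5), on $K$ we have
$$a_t(0)/T\le\ell_t\le4\nu\,a_t(0),\qquad \|\nabla\ell_t\|_2/\ell_t\le T.\tag{2}$$
Let $u^*$ attain the maximum in $\mathrm{Reg}_T$, and put $u=(1-1/T)u^*$. Then $\ell_t(u)\ge(1-1/T)^2a_t(u^*)$, so
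$$\mathrm{Reg}_T\le3+\sum_t\log\frac{\ell_t(u)}{\ell_t(z_t)},\qquad\phi(u)\le\nu\log T.\tag{3}$$

## 2 An IPM framework for online learning

### 2.1 Derivation of the online IPM

Fix a center $y$ and put $r_t(x)=\ell_t(x)/\ell_t(y)-1$. Up to a constant, the loss in round $t$ is $-r_t+\psi(r_t)$. We model it by $-r_t+r_t^2/4$ and track the minimizer of $\phi$ plus $\eta$ times the sum of the models.

**Deleting terms.** The quadratic model stops being a lower bound when $r_t$ is large. We therefore replace it by its tangent once $|r_t|\ge1/2$ at the current center. This changes neither the value nor the gradient at the center. The tangent lies a constant below the true loss everywhere, and this gap pays for the curvature that is lost.

**Blocks.** The center stays fixed during a block of rounds. A block ends when it has accumulated a constant amount of either drift or curvature in the local metric. Within the block, the played point follows the drift with a large step size. The resulting gain exceeds the cost of moving the center afterwards. One Gaussian Dikin direction is enough to collect this gain in expectation.

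**Annealing.** After a total allowance of $O(D\log(\nu T))$, every complete block lowers the bound on $\eta$ times the regret by a fixed amount. After enough blocks, the surplus pays for a restart with $\eta$ halved. There are only $O(\log T)$ restarts.

### 2.2 The algorithm

Set $\kappa=120$. Let $\rho=2^{-12}$ in the deterministic variant and $\rho=2^{-12}/\theta$ in the randomized one. Put
$$\Lambda=\log(1+9\nu^2T^4),\qquad B=\nu\log T+d\Lambda+2,\qquad N=\lceil12B/\rho^2\rceil.$$
The algorithm stores a set $S$ of *active* rounds $s$, each with its affine function $r_s$, gradient $b_s=\nabla r_s$, and weight $w_s$. Write
$$Q_S=\frac\eta2\sum_{s\in S}w_sb_sb_s^{\mathsf T}.$$

**Algorithm 1 (Online IPM).** For epochs $k=1,2,\dots$, set $\eta=2^{-17-k}$, $y=e=0$ and $S=\emptyset$. Then run $N$ blocks, each as follows.

1. Choose $P$ with $\nabla^2\phi(y)\preceq P\preceq1.1\nabla^2\phi(y)$. Set $H=P+Q_S$, $g=0$ and $\tau=0$.
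2. While $\mathsf n(g)<\rho$ and $\tau<1$, process the next round $t$:
   - Compute $z_t$, play $(1-1/T)z_t$, and observe $\ell_t$.
   - Set $r_t=\ell_t/\ell_t(y)-1$ and $b_t=\nabla r_t$.
   - Set $\tau_t=\eta\,\mathsf n(b_t)^2$ if this is at least $1/T$, and $\tau_t=0$ otherwise.
   - Update $g\leftarrow g+\eta b_t$ and $\tau\leftarrow\tau+\tau_t$.
3. Assign weights $w_t$ to the rounds of the block. Add those with $w_t>0$ to $S$.
4. With the enlarged $S$, compute $h=(P+Q_S)^{-1}(g-e)$. Set $e\leftarrow\nabla\phi(y+h)-\nabla\phi(y)-Ph$, and then $y\leftarrow y+h$.
5. Delete from $S$ every $s$ with $|r_s(y)|\ge1/2$.

After round $T$, finish steps 3–5 and stop. The two variants differ in the norm estimate $\mathsf n$, the point $z_t$, and the weights.

**Deterministic variant.** Use
$$\mathsf n(v)=\|v\|_{H^{-1}},\qquad z_t=y+\kappa H^{-1}g,\qquad w_t=\mathbf 1\{\tau_t>0\}.$$

**Randomized variant.** Let $q=\lceil16\log(4T^3)\rceil$. At the start of each block, draw independent vectors $\zeta,\zeta_1,\dots,\zeta_q\sim\mathcal N(0,H^{-1})$. Let $\mathcal G$ be the event $\|\zeta\|_{y,\infty}\le8\theta$, which two membership tests decide. With $\operatorname{clip}$ denoting projection onto $[-\rho,\rho]$, use
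$$\mathsf n(v)^2=\frac2q\sum_{i=1}^q\langle v,\zeta_i\rangle^2,\qquad z_t=y+\kappa\,\mathbf 1_{\mathcal G}\operatorname{clip}(\langle g,\zeta\rangle)\,\zeta.$$
In step 3, if $\tau>0$, choose one round $s$ of the block with probability $\tau_s/\tau$ and set $w_s=\tau/\tau_s$. All other weights are zero. Reservoir sampling makes this choice while storing only one candidate.

As a safeguard, if $\|h\|_y>1/5$ in step 4 or $k>\lceil\log_2T\rceil$, the algorithm plays $0$ in all remaining rounds.

## 3 Regret of the online IPM

### 3.1 Analysis of one epoch

In this subsection we ignore the safeguard and assume that every norm estimate satisfies
$$\|v\|_{H^{-1}}\le\mathsf n(v)\le2\|v\|_{H^{-1}}.\tag{4}$$
For the randomized variant, this means studying an *ideal process* in which each estimate is projected onto the interval (4). We remove this assumption in §3.2.

Fix an epoch with rate $\eta$. For a block $J$ with matrix $H=H_J$ and final drift $g_J$, define
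$$\gamma_J=\|g_J\|_{H^{-1}},\qquad\sigma_J=\eta\sum_{t\in J}\|b_t\|_{H^{-1}}^2,\qquad\tau_J=\sum_{t\in J}\tau_t.$$
Since $1+r_t\ge0$ on $K$ and $r_t(y)=0$, (F1) gives $\|b_t\|_{H^{-1}}\le1$. The loop test passed before the last round of $J$, so
$$\gamma_J\le\rho+\min(\eta,\sqrt{\eta\sigma_J}),\qquad\tau_J\le2,\qquad\sigma_J\le\tau_J+|J|/T.\tag{5}$$

Call $J$ *complete* if it ended because the loop test failed. A complete block has $\gamma_J\ge\rho/2$ or $\tau_J\ge1$. Therefore
$$\gamma_J^2+\tau_J/640\ge\rho^2/4,\qquad|J|\ge\rho/(2\eta).\tag{6}$$

Finally, let $W=\eta\sum w_s$, summed over the rounds deleted during the epoch. All sums in the next three lemmas range over this epoch. Their proofs are in §5.1.

**Lemma 3.1 (Path following).** Every Newton step has $\|h\|_y\le1/5$. For every $u\in\operatorname{int}K$,
$$\eta\sum_t\log(1+r_t(u))\le\phi(u)+1+4\sum_J\gamma_J^2-\frac W{80}+\eta\sum_t(w_t-1)\psi(r_t(u)).$$

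**Lemma 3.2 (Curvature).** We have $\sum_J\tau_J\le4W+12d\Lambda$.

Let $\mathcal F_J$ be generated by everything before block $J$ together with its vectors $\zeta_1,\dots,\zeta_q$. The sequence $(a_t)$ is fixed, and the updates of $g$ and $\tau$ do not involve $z_t$. Thus the set $J$ and all its $r_t$ and $\tau_t$ are $\mathcal F_J$-measurable. Given $\mathcal F_J$, the direction $\zeta$ still has law $\mathcal N(0,H^{-1})$. In the deterministic variant, conditional expectations can be ignored.

**Lemma 3.3 (Dikin steps).** Every $z_t$ lies in $K$. The quantity $Y_J=-\sum_{t\in J}\log(1+r_t(z_t))$ satisfies
$$\eta\,\mathbb E[Y_J\mid\mathcal F_J]\le-5\gamma_J^2+\sigma_J/640.$$

### 3.2 Proof of Theorem 1.3

**Regret under (4).** Take $u$ from (3), and define
$$Z_J=Y_J-\mathbb E[Y_J\mid\mathcal F_J]+\sum_{t\in J}(w_t-1)\psi(r_t(u)).$$
In the deterministic variant, $Z_J\le0$. In the randomized variant, $u$ is fixed and $\mathbb E[w_t\mid\mathcal F_J]\le1$, so $\mathbb E[Z_J\mid\mathcal F_J]\le0$. These variables are bounded, and there are at most $T$ blocks. Hence the sum of all $Z_J$ has nonpositive expectation.

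For epoch $k$, let
$$R_k=\sum_t\log\frac{\ell_t(u)}{\ell_t(z_t)}-\sum_JZ_J.$$
Since $\ell_t(u)/\ell_t(z_t)=(1+r_t(u))/(1+r_t(z_t))$, Lemmas 3.1 and 3.3 and (5) give
$$\eta R_k\le\nu\log T+1-\sum_J\gamma_J^2-\frac W{80}+\frac1{640}\Big(1+\sum_J\tau_J\Big).$$
Lemma 3.2 implies $W/80\ge\frac1{320}\sum_J\tau_J-d\Lambda$. Consequently,
$$\eta R_k\le B-\sum_J\Big(\gamma_J^2+\frac{\tau_J}{640}\Big).\tag{7}$$

Write $\eta_k=2^{-17-k}$, and let $m$ be the last epoch. Every earlier epoch has $N$ complete blocks, so (6) and (7) give $R_k\le-2B/\eta_k$ for $k<m$. Also, $R_m\le B/\eta_m$. If $m\ge2$, this equals $2B/\eta_{m-1}$ and is cancelled by $R_{m-1}$. In every case,
$$\sum_kR_k\le B/\eta_1=2^{18}B.$$
By (3), the regret of the deterministic variant and the expected regret of the ideal process are at most $3+2^{18}B=O(D\log(\nu T))$.

By (6), an epoch with $N$ complete blocks lasts at least $N\rho/(2\eta)\ge1/\eta$ rounds. Thus there are at most $\lceil\log_2T\rceil$ epochs. Together with Lemma 3.1, this shows that the safeguard is never triggered under (4).

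**Removing (4).** The center of a block determines all its potential queries to $\mathsf n$. They are the future vectors $b_t$ and their scaled prefix sums, at most $2T$ vectors in all.

For each of them, (4) fails only if a $\chi_q^2$ variable lies outside $[q/2,2q]$, which has probability at most $2e^{-q/16}$. The actual and ideal processes therefore coincide except with probability $4T^2e^{-q/16}\le1/T$.

In the actual process, the safeguard keeps $y$ in the interior. The test $\mathcal G$ and the clipping keep $z_t$ in $K$, regardless of the estimates. By (2), the sum in (3) has absolute value at most $T\log(4\nu T)$ in either process. Its two expectations differ by at most $2\log(4\nu T)$, which proves the randomized regret bound.

**Running time.** There are at most $\min(T,N\lceil\log_2T\rceil)$ blocks, each with one Newton step. Take $P=\nabla^2\phi(y)$, and maintain $Q_S$ by rank-one updates. Barrier evaluations, inversions and factorizations cost $O(d^\omega+\mathcal T)$ per block.

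In the deterministic variant, each round, insertion and deletion costs $O(d^2)$. Step 5 examines each round at most $N$ times, at total cost $O(NdT)$. Here $N=\widetilde O(D)$.

In the randomized variant, a round costs $O(qd)$. Drawing the Gaussians costs $O(qd^2)$ per block. Each block inserts at most one term, so $|S|\le N$ and the scan in step 5 costs $O(Nd)$. Here $N=\widetilde O(D\theta^2)$.

Adding these costs proves both time bounds. ∎

## 4 Examples

### 4.1 The simplex: Proof of Theorem 1.2

Write the portfolio weights as $s_i(x)=\frac1{d+1}+\langle c_i,x\rangle$ for $0\le i\le d$. Here $c_1,\dots,c_d$ are the standard basis vectors and $c_0=-\mathbf 1$. The barrier $\phi=-\sum_i\log((d+1)s_i)$ has $\nu=d+1$, and
$$\nabla^2\phi(y)=\sum_i\frac{c_ic_i^{\mathsf T}}{s_i(y)^2},\qquad\|v\|_{y,\infty}=\max_i\frac{|\langle c_i,v\rangle|}{s_i(y)}.$$
For the Gaussian in Definition 1.1, each $\langle c_i,\zeta\rangle/s_i(y)$ has variance at most one. We may therefore take $\theta=\sqrt{2\log(2d+2)}$. Theorem 1.3 gives the regret bounds, and $N=\widetilde O(d)$ in both variants.

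**Per-step implementation.** We maintain $(P+Q_S)^{-1}$ explicitly. At the start of an epoch, $P$ is a multiple of $I+\mathbf 1\mathbf 1^{\mathsf T}$, whose inverse is known. Each insertion or deletion costs $O(d^2)$ by the Sherman–Morrison formula.

Changes of $P$ are handled by the lazy updates of robust IPMs (Cohen et al., 2019; Lee and Vempala, 2021). We prove the version we need in §5.2.

**Lemma 4.1.** The matrices $P$ can be chosen in the form $\sum_i\lambda_ic_ic_i^{\mathsf T}$, with $\lambda_i>0$, so that updating the inverse for their changes costs $O(md^2\log^2N)$ over the first $m$ blocks of an epoch.

The deterministic variant now takes time $\widetilde O(d^2T)$, including the scans in step 5.

For the randomized variant, we have an explicit factorization $H=UU^{\mathsf T}$ with at most $d+1+N$ columns. As in Kook and Vempala (2024, §6.3), we generate a Gaussian as $H^{-1}U\xi$ with $\xi$ standard normal. Its covariance is $H^{-1}$, and it costs $\widetilde O(d^2)$.

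Thus a round costs $\widetilde O(d)$ and a block costs $\widetilde O(d^2)$ amortized. There are $\widetilde O(\min(d,T))$ blocks, and the algorithm stores $\widetilde O(d)$ vectors. ∎

### 4.2 Density matrices: Proof of Corollary 1.4

Here $d=n^2-1$. We use the scaled barrier $-n\log\det X$ on the hyperplane $\operatorname{Tr}X=1$. It has parameter $n^2$, minimizer $I/n$, and $\mathcal T=O(n^4)$. The scaling and the link to Gaussian matrix ensembles follow Kook and Vempala (2024, §5.3).

We have $\|V\|_{X,\infty}=\|X^{-1/2}VX^{-1/2}\|_{\mathrm{op}}$. Without the trace constraint, the Dikin Gaussian is $n^{-1/2}X^{1/2}\Xi X^{1/2}$, where $\Xi$ is a standard Gaussian Hermitian matrix. The expectation of its norm is $n^{-1/2}\,\mathbb E\|\Xi\|_{\mathrm{op}}=O(1)$.

The constrained Gaussian is its orthogonal projection in the local inner product. The complementary part is independent and centered, so Jensen's inequality gives $\theta=O(1)$. Theorem 1.3 completes the proof. ∎

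### 4.3 Exp-concave losses: Proof of Corollary 1.5

The played point $x_t$ is interior. Given $v_t\in\partial f_t(x_t)$, put $a_t(x)=1-\alpha\langle v_t,x-x_t\rangle$. Concavity of $e^{-\alpha f_t}$ gives
$$0\le e^{\alpha(f_t(x_t)-f_t(x))}\le a_t(x)\qquad\text{for }x\in K.$$
Since $a_t(x_t)=1$, it follows that $\alpha(f_t(x_t)-f_t(x))\le\log a_t(x)-\log a_t(x_t)$. Apply Theorem 1.3(1), which holds for every sequence, including one that depends on the plays. ∎

## 5 Proofs

### 5.1 Regret of the online IPM (§3)

#### 5.1.1 Path following

*Proof of Lemma 3.1.* When round $s$ is deleted, record $v_s=r_s(y)/2$ at the current center. Define
$$M(x)=\phi(x)-\eta\sum_tr_t(x)+\frac\eta4\sum_{s\in S}w_sr_s(x)^2+\eta\sum_{s\text{ deleted}}w_s\big(v_sr_s(x)-v_s^2\big),$$
where $t$ ranges over the finished blocks. This convex function is $\phi$ plus a quadratic with Hessian $Q_S$.

We show by induction that, between blocks,
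$$\nabla M(y)=e,\qquad\|e\|_y^*\le1/10,\qquad|r_s(y)|<1/2\ \text{ for all }s\in S.$$
These conditions hold initially, when also $M(y)=0$.

**The Newton step.** Let $M^+$ and $Q^+$ include the terms of the next block $J$. Each new $r_t$ vanishes at $y$, so $M^+(y)=M(y)$ and $\nabla M^+(y)=e-g_J$. Put $\delta_J=\|h\|_{P+Q^+}$. Since $P+Q^+\succeq H\succeq\nabla^2\phi(y)$, (5) gives
$$\|h\|_y\le\delta_J\le\gamma_J+\|e\|_y^*\le1/5.\tag{8}$$
In particular, $y+h$ is interior. By convexity,
$$M^+(y+h)\ge M(y)+\langle e-g_J,h\rangle=M(y)-\delta_J^2.\tag{9}$$

The equation $(P+Q^+)h=g_J-e$ shows that
$$\nabla M^+(y+h)=\nabla\phi(y+h)-\nabla\phi(y)-Ph=:e^+,$$
which is the updated value of $e$. Integrating (F2) along the step and using the bounds on $P$, we obtain
$$\|e^+\|_{y+h}^*\le\frac1{1-\delta_J}\Big(\frac{\delta_J^2}{1-\delta_J}+\frac{\delta_J}{10}\Big)\le\frac{\delta_J}2\le\frac1{10}.\tag{10}$$

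**Deletion.** For $s$ in the enlarged set $S$, apply (F1) to $1+r_s$. This gives
$$|r_s(y+h)-r_s(y)|\le(1+r_s(y))\|h\|_y\le3/10.$$
Every deleted round therefore has $1/4\le|v_s|\le1/2$. The function $v_sr_s-v_s^2$ is tangent to $r_s^2/4$ at the new center. Hence deletion preserves the value and gradient of the model there, and the induction is complete.

**Comparison with $u$.** By (8) and (10), $\delta_J\le\gamma_J+\delta_{J-1}/2$, where $J-1$ is the preceding block and $\delta_0=0$. The triangle inequality in $\ell_2$ gives $\sum_J\delta_J^2\le4\sum_J\gamma_J^2$. At the end of the epoch, (9) thus yields
$$M(y)\ge-4\sum_J\gamma_J^2.$$

Now set $v_s=r_s(y)/2$ for the rounds that are still active, and replace their quadratics by tangents as well. The resulting function $\bar M$ is $\phi$ plus an affine function, with $\bar M(y)=M(y)$ and $\nabla\bar M(y)=e$. By (F3) and (1),
$$\bar M(u)\ge M(y)-\tfrac1{10}\|u-y\|_y+\psi(\|u-y\|_y)\ge M(y)-1.$$

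On the other hand, (1) gives $v_sr_s(u)-v_s^2\le\psi(r_s(u))-v_s^2/5$. For deleted rounds, $v_s^2/5\ge1/80$. Therefore
$$\bar M(u)\le\phi(u)+\eta\sum_t\big(-r_t(u)+w_t\psi(r_t(u))\big)-\frac W{80}.$$
The lemma follows from the last three displays and the identity $-r+\psi(r)=-\log(1+r)$. ∎

#### 5.1.2 Curvature

*Proof of Lemma 3.2.* In both variants, $\sum_{t\in J}w_t\tau_t=\tau_J$ and $w_t\le2T$. If $w_t>0$, then $\tau_t>0$, and (4) gives $\tau_t/4\le\eta\|b_t\|_{H_J^{-1}}^2\le\tau_t$. Thus
$$\tau_J/4\le\eta\sum_{t\in J}w_t\|b_t\|_{H_J^{-1}}^2\le2.\tag{11}$$

Call a round a *survivor* if it is active at the end of the epoch. Since $\|b_t\|_{H_J^{-1}}\le1$, the deleted rounds contribute at most $W$ to the sum over $J$ of the middle term in (11). Let $\mu_J\le2$ be the contribution of the survivors in $J$. It remains to show that $\sum_J\mu_J\le3d\Lambda$.

Define
$$A_J=(3\nu)^{-2}I+\frac\eta2\sum_{\text{survivors }s\text{ before }J}w_sb_sb_s^{\mathsf T}.$$
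All rounds in this sum are active at the start of $J$. Hence (F5) gives $A_J\preceq H_J$. Using $\det(I+C)\ge1+\operatorname{Tr}C$ for $C\succeq0$, we get
$$\log\frac{\det A_{J+1}}{\det A_J}\ge\log\Big(1+\frac{\mu_J}2\Big)\ge\frac{\mu_J}3.$$
By (2), $\|b_s\|_2\le T$. The final matrix is therefore at most $((3\nu)^{-2}+T^4)I$. Summing over $J$ gives $\sum_J\mu_J\le3d\Lambda$. ∎

#### 5.1.3 Dikin steps

*Proof of Lemma 3.3.* Let $g_t$ be the drift just before round $t$. The loop test and (4) give $\|g_t\|_{H^{-1}}<\rho$.

The norm $\|z_t-y\|_{y,\infty}$ is at most $\kappa\rho$ in the deterministic variant and at most $8\kappa\rho\theta$ in the randomized one. Both bounds are below $1/2$, so $z_t\in K$. Since $r_t(y)=0$ and $r_t\ge-1$ on $K$, we also have $|r_t(z_t)|\le1/2$. Consequently,
$$Y_J\le\sum_{t\in J}\big(-r_t(z_t)+r_t(z_t)^2\big).$$

All expectations below are conditional on $\mathcal F_J$. Our constants satisfy $\kappa\eta+\kappa^2\rho^2\le1/640$, so it suffices to prove
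$$\eta\,\mathbb E\sum_{t\in J}r_t(z_t)\ge5\gamma_J^2-\kappa\eta\sigma_J,\qquad\eta\,\mathbb E\sum_{t\in J}r_t(z_t)^2\le\kappa^2\rho^2\sigma_J.\tag{12}$$

**Deterministic variant.** Expanding $\|g_J\|_{H^{-1}}^2$ gives
$$\eta\sum_tr_t(z_t)=\kappa\sum_t\langle\eta b_t,H^{-1}g_t\rangle=\frac\kappa2(\gamma_J^2-\eta\sigma_J).$$
Also, $|r_t(z_t)|\le\kappa\rho\|b_t\|_{H^{-1}}$. These two facts imply (12).

**Randomized variant.** The second inequality in (12) follows from $|r_t(z_t)|\le\kappa\rho|\langle b_t,\zeta\rangle|$.

For the first, let $\Psi(s)=\int_0^s\operatorname{clip}(v)\,dv$. Then $\Psi'$ is $1$-Lipschitz and $\Psi(s)\ge\frac12\min(|s|,\rho)^2$. With $\beta_t=\eta\langle b_t,\zeta\rangle$,
$$\Psi(\langle g_t,\zeta\rangle+\beta_t)-\Psi(\langle g_t,\zeta\rangle)\le\operatorname{clip}(\langle g_t,\zeta\rangle)\,\beta_t+\beta_t^2/2.$$
Summing over the block gives
$$\eta\sum_tr_t(z_t)\ge\kappa\,\mathbf 1_{\mathcal G}\,\Psi(\langle g_J,\zeta\rangle)-\frac\kappa2\sum_t\beta_t^2.\tag{13}$$

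Since $H^{-1}\preceq\nabla^2\phi(y)^{-1}$, the Gaussian of Definition 1.1 is distributed as $\zeta$ plus an independent centered Gaussian. Jensen's inequality gives $\mathbb E\|\zeta\|_{y,\infty}\le\theta$, so $\mathbb P(\mathcal G)\ge7/8$ by Markov's inequality.

The variable $\langle g_J,\zeta\rangle$ is centered Gaussian with variance $\gamma_J^2$. Its absolute value is at least $\gamma_J$ with probability at least $0.31$. Both events therefore hold with probability at least $1/6$. Since $\mathbb E\sum_t\beta_t^2=\eta\sigma_J$, (13) yields
$$\eta\,\mathbb E\sum_tr_t(z_t)\ge\frac\kappa{12}\min(\gamma_J,\rho)^2-\frac\kappa2\eta\sigma_J.$$

By (5), $\gamma_J\le\min(\gamma_J,\rho)+\sqrt{\eta\sigma_J}$. Thus $\min(\gamma_J,\rho)^2\ge\gamma_J^2/2-\eta\sigma_J$. Since $\kappa/24=5$, this proves (12). ∎

### 5.2 Examples (§4)

*Proof of Lemma 4.1.* Let $y^{(m)}$ be the center after $m$ Newton steps of the epoch, and put $L_i^{(m)}=\log s_i(y^{(m)})$. Every executed step has $\|h\|_y\le1/5$, so $\|L^{(m)}-L^{(m-1)}\|_2\le1/4$.

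Maintain stored slacks $\bar s_i$, initially exact, and use
$$P=\exp(0.04)\sum_i\frac{c_ic_i^{\mathsf T}}{\bar s_i^2}.$$
Let $\varepsilon=0.01/(1+\log_2N)$. After step $m$, reset $\bar s_i$ to its exact value if
$$|L_i^{(m)}-L_i^{(m-2^j)}|\ge\varepsilon\quad\text{for some }j\ge0\text{ with }2^j\mid m.$$

The interval since the last reset of coordinate $i$ splits into at most $2(1+\log_2N)$ dyadic intervals. On each of them, $L_i$ changes by less than $\varepsilon$, since otherwise a later reset would have occurred. Hence $|\log(\bar s_i/s_i(y))|\le0.02$, which gives $\nabla^2\phi(y)\preceq P\preceq1.1\nabla^2\phi(y)$.

Let $2^j$ be the largest power of two dividing $m$. By the bound on the increments of $L$, the number $R\le d+1$ of coordinates reset at step $m$ is $O(4^j/\varepsilon^2)$. The Woodbury identity updates the inverse in time
$$O(d^2R^{\omega-2})\le O(d^2\sqrt R)=O(d^22^j/\varepsilon).$$
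A given $j$ occurs at most once in every $2^j$ steps. Summing over $j\le\log_2N$ proves the lemma. ∎
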